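\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[a4paper,left=20mm,right=20mm,top=25mm,bottom=25mm]{geometry}
\usepackage{hyperref}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dimu}{\underline{dim}}
\DeclareMathOperator{\wt}{wt}

\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{Lemma}[proposition]{Lemma}
\newtheorem{LemmaS}{Lemma}[section]
\newtheorem{propositionS}[LemmaS]{Proposition}
\newtheorem{corollaryS}[LemmaS]{Corollary}
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem*{Definition}{Definition}
\newtheorem*{Remark}{Remark}
\newtheorem*{Example}{Example}

\begin{document}

\title[Ordered coverings and monotone expanders]{Ordered coverings of generalized Kronecker quivers and almost optimal monotone expanders}
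\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A bipartite graph is $d$-monotone if its edges are given by $d$ increasing partial maps, that is, if it is an ordered covering of the Kronecker quiver with $d$ arrows. We construct explicit regular $d$-monotone graphs with normalized second singular value at most $\beta$ and
\[ d\leq \beta^{-2-o(1)}. \]
The exponent is optimal, and this solves a problem of Jeronimo, Mittal, Roy and Wigderson. We also construct explicit lossless monotone expanders of constant degree. The proofs are elementary. In particular, we obtain monotone expanders of constant degree without the theorem of Bourgain and Yehudayoff on expansion in $\mathrm{SL}_2(\mathbb{R})$.
\end{abstract}

\maketitle

\section*{Introduction}

For $n\in\NN$ let $[n]:=\{0,\ldots,n-1\}$. A family $F=(f_1,\ldots,f_d)$ of strictly increasing partial maps $[n]\to[n]$ defines a bipartite graph with an edge from $x$ to $f_j(x)$ whenever $f_j(x)$ is defined. Multiple edges are allowed. Such a graph is called $d$-monotone, and $d$ is its monotone degree. We write $F(S):=\bigcup_j f_j(S)$ for the neighbourhood of $S\subseteq[n]$. If the graph is regular, then $\sigma(F)$ denotes the second largest singular value of its biadjacency matrix, divided by the vertex degree.

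Even the existence of monotone expanders of constant degree is a delicate matter, because the usual counting argument does not apply to increasing maps. Dvir and Shpilka \cite{DS} obtained degree $O(\log n)$ from translations. Dvir and Wigderson \cite{DW} lowered this to any fixed iterate of the logarithm by a graph product. Constant degree was reached by Bourgain and Yehudayoff \cite{Bo,BY}, who extended the Bourgain--Gamburd method to $\mathrm{SL}_2(\mathbb{R})$. As Dvir points out in \cite{Dv}, theirs has been the only construction and the only existence proof.

The expansion obtained in this way is far from optimal. Jeronimo, Mittal, Roy and Wigderson \cite[Corollary 5.13]{JMRW} amplified the graphs of \cite{BY} to graphs with $\sigma(F)\leq\beta$ and vertex degree $\beta^{-2-o(1)}$, but with monotone degree $\beta^{-O(1)}$. In their introduction they pose the problem of reaching the almost Ramanujan trade-off for the monotone degree. As for vertex expansion, composing the maps of \cite{BY} expands small sets by a factor $d^{\alpha}$ for some $\alpha>0$. Ordinary graphs can expand by the factor $(1-\eps)d$ and are then called lossless \cite{CRVW,Go}. For monotone graphs of constant degree we know of no earlier proof that even a factor proportional to $d$ is possible.

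We view a $d$-monotone graph as a covering of the Kronecker quiver $\Gamma_d$ with ordered fibres. Parts of our argument loosely resemble Bissinger's work \cite{Bi} with the universal covering of $\Gamma_d$. He decides a property of a push-down at an extremal vertex of a tree \cite[Theorem 3.1]{Bi}, and he builds new objects in the covering by gluing translates of a given one while keeping its invariants under control \cite[Sections 4, 5]{Bi}. The first step extends to all ordered coverings (Section \ref{S:cov}). We construct expanding coverings by gluing translates of smaller ones (Section \ref{S:glue}), and we prove lossless expansion by counting edges at the extremal heavy vertices of a tree (Section \ref{S:tree}).

The gluing step is a form of the zig-zag product \cite{RVW}, and it is close in spirit to \cite{DW}. The new point is that we only use translations which are short compared with the underlying interval, and we only ask for contraction of rapidly oscillating functions, as in the restricted spectral gap of \cite{BY}. The errors of the successive steps then form a geometric series, and the iteration can go on indefinitely. This gives a short elementary construction of monotone expanders of constant degree. It also gives something more: expanding permutations which consist of only eight increasing pieces, however small the prescribed singular value is. We arrive at our main theorems. Here \emph{explicit} means computable by a deterministic algorithm in time polynomial in $n$, the other parameters being fixed.

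\begin{TheoremA}
There is an absolute constant $C$ with the following property. For each $\beta\in(0,1/16]$ there are $d,n_0\in\NN$ with
\[ d\leq\beta^{-2}\exp\Bigl(C\sqrt{\log(1/\beta)}\,\log\log(1/\beta)\Bigr) \]
and, for every $n=2^vn_0$ with $v\in\NN_0$, an explicit regular $d$-monotone graph $F$ on $[n]\sqcup[n]$ with $\sigma(F)\leq\beta$.
\end{TheoremA}

\begin{TheoremB}
For each $\eps>0$ there are $c>0$ and $d_0\in\NN$ with the following property. For every $d\geq d_0$ and all sufficiently large $n$ there is an explicit $d$-monotone graph $F$ on $[n]\sqcup[n]$ such that
\[ |F(S)|\geq(1-\eps)\,d\,|S|\qquad\text{for all } S\subseteq[n] \text{ with } |S|\leq cn/d. \]
\end{TheoremB}

\noindent The exponent $2$ in Theorem A cannot be lowered, and the bound on $|S|$ in Theorem B has the optimal order in $d$. The two theorems concern different graphs. To pass from the gluing construction to Theorem A we use the wide zig-zag product of Ben-Aroya and Ta-Shma \cite{BT}. For Theorem B we combine it with an inner graph of constant size, following the scheme of \cite{CRVW,Go}. The inner graph has to be monotone as well, and it is provided by Section \ref{S:tree}.

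\section{Preliminaries and Motivation}

\subsection{Notation and basic results}

Increasing always means strictly increasing. Products of ordered sets carry the lexicographic order, the first factor being the most significant. We say that a map has $m$ \emph{pieces} if its domain is the disjoint union of at most $m$ sets on each of which it is increasing. If $f$ has $m$ pieces and $f'$ has $m'$ pieces, then $f'\circ f$ has $mm'$ pieces. A rotation $x\mapsto x+a \bmod n$ of $[n]$ has two pieces.

All norms are $\ell^2$-norms or the associated operator norms. For an injective map $f$ the operator $f^*g:=g\circ f$ has norm at most $1$. The \emph{averaging operator} of a finite family of injective maps is the mean of the operators $f^*$. Thus $D$ permutations of $[n]$ with $m$ pieces each define a $D$-regular $mD$-monotone graph $F$, and $\sigma(F)$ is the norm of their averaging operator on the space $\mathbf 1^\perp$ of functions with sum zero.

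\begin{Remark}
Let $F$ be $D$-regular and $d$-monotone, so that $D\leq d$. The squares of the entries of the normalized biadjacency matrix add up to at least $n/D$. Hence $1+(n-1)\sigma(F)^2\geq n/d$. A family with $n\to\infty$ and $\sigma(F)\leq\beta$ therefore has $d\geq\beta^{-2}$.
\end{Remark}

\subsection{Averages of translations}

On $\ell^2(\ZZ)$ let $(\tau_ag)(x):=g(x+a)$, and for $W,h\in\NN$ put
\[ E_{W,h}:=\frac1W\sum_{i\in[W]}\tau_{ih}. \]
The sets $ih+[h]$ with $i\in\ZZ$ are called $h$-\emph{blocks}. We denote by $P_h$ the orthogonal projection onto the functions which are constant on each $h$-block. It commutes with $\tau_h$.

\begin{Definition}
A sequence $s_1,\ldots,s_D\in[W]$ is a $\mu$-\emph{sample} of $[W]$ if every unitary operator $\tau$ satisfies
\[ \Bigl\|\frac1D\sum_{j=1}^D\tau^{s_j}-\frac1W\sum_{s\in[W]}\tau^s\Bigr\|\leq\mu. \]
\end{Definition}

The following fact is standard, compare \cite{AR}.

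\begin{Lemma}\label{L:sample}
There is an absolute constant $C_0$ such that for $0<\mu\leq1/2$ and $D\geq C_0\mu^{-2}\log(W/\mu)$ a $\mu$-sample of $[W]$ of length $D$ can be computed in time polynomial in $W$ and $D$.
\end{Lemma}

\begin{proof}
By the spectral theorem it suffices to consider the scalars $\tau=e^{2\pi i\theta}$. The difference of the two means is then a function of $\theta$ whose derivative is bounded by $4\pi W$. So it is enough to bound it by $\mu/2$ at $\lceil8\pi W/\mu\rceil$ equally spaced points of $[0,1]$. Choose the $s_j$ independently and uniformly. By Hoeffding's inequality, applied to the real and imaginary parts, the bound fails at a given point with probability at most $4e^{-\mu^2D/32}$. For large $C_0$ these probabilities add up to less than $1/2$. The method of conditional expectations \cite[Chapter 16]{AS}, applied to the sum of the exponential moments behind these estimates, finds the $s_j$ one after another.
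\end{proof}

\begin{Lemma}\label{L:window}
Let $W,h,h'\in\NN$.
\begin{enumerate}[label=$(\alph*)$]
\item Assume that $R:=h/h'$ is an integer and $R\leq W$. If $P_{h'}g=g$ and $P_hg=0$, then $\|E_{W,h'}g\|\leq\frac{2R}{W}\|g\|$.
\item For $m\in\NN_0$ we have $\|(\tau_{mh'}-1)E_{W,h'}\|\leq 2m/W$.
\end{enumerate}
\end{Lemma}

\begin{proof}
$(a)$ Consider the points $x+ih'$ with $i\in[W]$. If an $h$-block contains $R$ of them, then the values of $g$ at these points add up to zero. Only the first and the last block which they meet can contain fewer. Hence $W|E_{W,h'}g|$ is bounded pointwise by the sum of the functions $|\tau_{ih'}g|$ with $i<R$ or $i\geq W-R$.

$(b)$ We have $W(\tau_{mh'}-1)E_{W,h'}=(\tau_{Wh'}-1)\sum_{i\in[m]}\tau_{ih'}$.
\end{proof}

\section{Covering Theory}\label{S:cov}

Let $\Gamma_d$ be the quiver with vertices $1,2$ and arrows $\gamma_1,\ldots,\gamma_d\colon1\to2$, and let $k$ be a field.

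\begin{Definition}
Let $X,Y$ be totally ordered sets and let $F=(f_1,\ldots,f_d)$ be increasing partial maps $X\to Y$. The quiver $Q_F$ has vertex set $X\sqcup Y$ and an arrow $x\to f_j(x)$ whenever $f_j(x)$ is defined. The morphism $\pi\colon Q_F\to\Gamma_d$ which sends this arrow to $\gamma_j$ is called an \emph{ordered covering}. (An arrow need not lift at every vertex.) For a finite-dimensional representation $M$ of $Q_F$, the \emph{push-down} $\pi_*M$ has the spaces $\bigoplus_{x\in X}M_x$ and $\bigoplus_{y\in Y}M_y$, and $\gamma_j$ acts by the sum of the maps attached to the arrows above it.
\end{Definition}

The next lemma is a common form of the extremal vertex argument of \cite[Theorem 3.1]{Bi} and the leading term argument of \cite{DS,DW}.

\begin{LemmaS}\label{L:push}
For every subrepresentation $U\subseteq\pi_*M$ there is a subrepresentation $M'\subseteq M$ with $\dimu\pi_*M'=\dimu U$.
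\end{LemmaS}

\begin{proof}
For $x\in X$ let $M'_x$ be the image of $U_1\cap\bigoplus_{x'\leq x}M_{x'}$ under the projection onto $M_x$. Define $M'_y$ for $y\in Y$ in the same way. These spaces are the factors of filtrations of $U_1$ and $U_2$, so the dimensions are as claimed. Let $\alpha\colon x\to y$ lie above $\gamma_j$, and let $u\in U_1\cap\bigoplus_{x'\leq x}M_{x'}$. Since $f_j$ is increasing, $\gamma_ju$ lies in $U_2\cap\bigoplus_{y'\leq y}M_{y'}$ and has the component $M(\alpha)u_x$ at $y$. Hence $M(\alpha)M'_x\subseteq M'_y$.
\end{proof}

\begin{Example}
The vertices of the universal covering of $\Gamma_d$ are reduced walks, that is, elements of the free group on $\gamma_1,\ldots,\gamma_d$. The arrows are the left multiplications by the $\gamma_j$. A left-invariant order on the free group makes this an ordered covering. For the dimension vectors $(1,b)$ with $b<d$, the lemma shows that $\pi_*M$ has the equal kernels property if all arrows act injectively on $M$. This is the main implication of \cite[Theorem 3.1]{Bi}.
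\end{Example}

For $X=Y=[n]$ let $K_F$ be the push-down of the representation with the space $k$ at each vertex and the identity at each arrow. Lemma \ref{L:push} and the coordinate subspaces show that
\begin{equation}\label{E:equal}
\min_{\dim U=a}\ \dim\sum_{j=1}^d\gamma_jU=\min_{|S|=a}|F(S)|\qquad(0\leq a\leq n),
\end{equation}
where $U$ runs through the subspaces of $(K_F)_1$. So monotone expanders are precisely the ordered coverings for which $K_F$ is an expander representation in the sense of \cite{Re}. From now on we work in the covering.

\section{Gluing translates of ordered coverings}\label{S:glue}

\subsection{Coverings with a restricted spectral gap}

\begin{proposition}\label{P:core}
There is an absolute constant $\lambda_0>0$ with the following property. Let $\lambda\leq\lambda_0$ and $h\geq1$ be powers of $2$. Then there is a family of $\lambda^{-6}$ increasing maps $\ZZ\to\ZZ$, with averaging operator $A$, such that
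\begin{enumerate}[label=$(\alph*)$]
\item each map $f$ of the family satisfies $0\leq f(x)\leq(1+\lambda)x+10h/\lambda$ for all $x\geq0$,
\item $\|Ag\|\leq\lambda\|g\|$ for all $g\in\ell^2(\ZZ)$ with $P_hg=0$.
\end{enumerate}
The values $f(x)$ with $x\geq0$ can be computed in time polynomial in $h$, $1/\lambda$ and $x$.
\end{proposition}

\begin{proof}
Put $\mu:=\lambda/8$, $D:=\lambda^{-3}$ and $R:=\lambda^{-9}$. We choose $\lambda_0\leq1/64$ so small that for all $\lambda\leq\lambda_0$ we have $12\mu^{-8}\leq R$, and Lemma \ref{L:sample} gives $\mu$-samples of length $D$ of all $[W]$ with $W\leq R/\mu$. We argue by induction on $h$, for all $\lambda\leq\lambda_0$ at once.

If $h\leq R$, take a $\mu$-sample $(s_j)$ of $[h/\mu]$ of length $D$ and the translations $x\mapsto x+s_j$, each repeated $D$ times. Then $(a)$ is clear. Lemma \ref{L:window}$(a)$ with $h'=1$ gives $\|Ag\|\leq(\mu+2\mu)\|g\|$ whenever $P_hg=0$.

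Now let $h>R$ and $h':=h/R$. By induction there is a family $(f_a)$ for the pair $(\mu,h')$. We index it by $a\in\ZZ/\Delta\ZZ$, where $\Delta:=\mu^{-6}$, and denote its averaging operator by $A'$. Put
\[ N:=10h'/\mu^2,\qquad N':=(1+2\mu)N,\qquad W:=R/\mu. \]
Both $N$ and $N'$ are multiples of $h'$. By $(a)$ each $f_a$ maps $[N]$ into $[N']$. Moreover
\begin{equation}\label{E:short}
\Delta N'\leq12\mu^{-8}h'\leq h.
\end{equation}
We glue translates of the maps $f_a$ to a single increasing map
\[ G\colon\ZZ\to\ZZ,\qquad G(tN+x):=tN'+f_t(x)\qquad(t\in\ZZ,\ x\in[N]). \]
Let $(s_i)$ and $(s'_j)$ be $\mu$-samples of length $D$ of $[\Delta]$ and $[W]$, respectively. The new family consists of the $D^2=\lambda^{-6}$ increasing maps
\[ F_{ij}(z):=G(z+s_iN)+s'_jh'. \]
For $z\geq0$ we have $0\leq G(z)\leq(1+2\mu)z+N'$. Using \eqref{E:short} we get
\[ 0\leq F_{ij}(z)\leq(1+2\mu)z+\Delta N'+Wh'\leq(1+\lambda)z+h+8h/\lambda, \]
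which proves $(a)$.

The averaging operator of the $F_{ij}$ is $A=HG^*H'$, where $H$ is the mean of the $\tau_{s_iN}$ and $H'$ is the mean of the $\tau_{s'_jh'}$. With $E:=E_{\Delta,N}$ and $E':=E_{W,h'}$ we therefore have
\begin{equation}\label{E:1}
\|A-EG^*E'\|\leq2\mu.
\end{equation}
Let $P_hg=0$ and $\|g\|=1$. Write $g=g'+g''$ with $g':=P_{h'}g$. Then $P_hg'=0$, and Lemma \ref{L:window}$(a)$ gives
\begin{equation}\label{E:2}
\|EG^*E'g'\|\leq\|E'g'\|\leq2\mu.
\end{equation}
The function $v:=E'g''$ satisfies $\|v\|\leq1$ and $P_{h'}v=0$. For $i\in[\Delta]$ we have $iN'/h'\leq R$ by \eqref{E:short}, so Lemma \ref{L:window}$(b)$ yields $\|\tau_{iN'}v-v\|\leq2\mu$. Define injective maps $G_i(tN+x):=tN'+f_{t+i}(x)$. Then $G(z+iN)=G_i(z)+iN'$, so that $EG^*v=\frac1\Delta\sum_iG_i^*\tau_{iN'}v$. It follows that
\begin{equation}\label{E:3}
\|EG^*v-w\|\leq2\mu,\qquad\text{where } w:=\frac1\Delta\sum_{i\in[\Delta]}G_i^*v.
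\end{equation}
For $t\in\ZZ$ let $v_t(y):=v(tN'+y)$ if $y\in[N']$, and $v_t(y):=0$ otherwise. Since $h'$ divides $N'$, we have $P_{h'}v_t=0$. As $t+i$ runs through all residues modulo $\Delta$, we have $w(tN+x)=(A'v_t)(x)$ for $x\in[N]$. The induction hypothesis gives
\begin{equation}\label{E:4}
\|w\|^2\leq\mu^2\sum_{t\in\ZZ}\|v_t\|^2\leq\mu^2.
\end{equation}
By \eqref{E:1}--\eqref{E:4} we conclude $\|Ag\|\leq7\mu\leq\lambda$.

The recursion has depth at most $\log_2h$, and it passes from $\lambda$ to $\lambda/8$ only if $\lambda^{-9}<h$. Hence all numbers $D$, $W$ which occur are polynomially bounded in the initial values of $h$ and $1/\lambda$. The last assertion follows from Lemma \ref{L:sample}.
\end{proof}

\subsection{Two consequences}

\begin{proposition}\label{P:perm}
Let $\lambda\leq\lambda_0$ and $h\geq1$ be powers of $2$, and let $N:=16h/\lambda^2$. There is an explicit family of $256\lambda^{-10}$ permutations of $[N]$, each with $8$ pieces, whose averaging operator has norm at most $2\sqrt\lambda$ on $\mathbf 1^\perp$.
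\end{proposition}

\begin{proof}
Put $m:=16/\lambda^2$ and $N_0:=(1-2\lambda)N$, which is a multiple of $h$. Each map $f$ of Proposition \ref{P:core} sends $[N_0]$ into $[N]$, since $(1+\lambda)N_0\leq(1-\lambda)N$ and $10h/\lambda<\lambda N$. We extend $f|_{[N_0]}$ to a permutation $\bar f$ with two pieces, by mapping $I:=[N]\setminus[N_0]$ increasingly onto the remaining points. Our family consists of the $\lambda^{-6}m^2$ permutations
\[ x\mapsto\bar f(x+ih)+jh\qquad(i,j\in[m]), \]
with sums taken modulo $N$. They have $8$ pieces. Their averaging operator is $E\bar AE$, where $\bar A$ is the averaging operator of the $\bar f$ and $E$ is the orthogonal projection onto the $h$-periodic functions.

Let $g\in\mathbf 1^\perp$. Then $Eg$ has sum zero on every $h$-block. Extending it by zero to $\ZZ$ and applying Proposition \ref{P:core}$(b)$, we see that the restriction of $\bar AEg$ to $[N_0]$ has norm at most $\lambda\|g\|$. Its restriction to $I$ has norm at most $\|g\|$. Since $I$ consists of $2\lambda m$ of the $m$ blocks, $E$ has norm $\sqrt{2\lambda}$ on the functions supported in $I$. Thus $\|E\bar AEg\|\leq(\lambda+\sqrt{2\lambda})\|g\|\leq2\sqrt\lambda\,\|g\|$.
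\end{proof}

\begin{Remark}
For a regular graph $F$, the Cauchy--Schwarz inequality gives the familiar bound $|F(S)|\geq|S|/(|S|/N+\sigma(F)^2)$. With a fixed $\lambda$, Proposition \ref{P:perm} therefore already provides monotone graphs of constant degree in which $|F(S)|\geq\frac43|S|$ for all $|S|\leq N/2$.
\end{Remark}

For Theorem B we need maps which are increasing on their whole domain.

\begin{Lemma}\label{L:outer}
Let $0<\eps,\delta<1$, let $\lambda\leq\min\{\lambda_0,\delta\}$ be a power of $2$, and let $N\geq10/\lambda^2$ and $N':=\lceil(1+4\delta)N\rceil$. There is an explicit family of $\Delta$ increasing maps $\varphi_a\colon[N]\to[N']$, where $\Delta$ is a power of $2$ with $\lambda^{-6}\leq\Delta\leq\lambda^{-9}$, such that the following holds. Let $Y\subseteq[N']$ with $|Y|\leq\eps\delta N/4$, and let $\omega(x)$ be the proportion of indices $a$ with $\varphi_a(x)\in Y$. Then
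\[ \sum_{x\in[N]}\omega(x)\leq|Y|\qquad\text{and}\qquad|\{x\in[N]\mid\omega(x)>\eps/2\}|\leq16\lambda^2|Y|/\eps^2. \]
\end{Lemma}

\begin{proof}
Let $h$ and $m$ be the powers of $2$ with $\lambda^2N/20<h\leq\lambda^2N/10$ and $\delta N\leq mh<2\delta N$. Then $1\leq m\leq40\lambda^{-2}\leq\lambda^{-3}$. Take the maps $x\mapsto f(x)+jh$, where $f$ is as in Proposition \ref{P:core} and $j\in[m]$. On $[N]$ their values are smaller than $(1+2\lambda)N+2\delta N\leq N'$. The first inequality holds because the maps are injective. For the second one write
\[ \omega=AE_{m,h}P_h1_Y+AE_{m,h}(1-P_h)1_Y. \]
The first summand is bounded pointwise by $|Y|/(mh)\leq\eps/4$. The second has norm at most $\lambda\sqrt{|Y|}$, because $P_h$ commutes with $E_{m,h}$. So it exceeds $\eps/4$ at no more than $16\lambda^2|Y|/\eps^2$ points.
\end{proof}

\section{Considerations in a tree}\label{S:tree}

We now construct lossless coverings whose degree is a small power of their size. Fix $r\in\NN$ and $0<\eps,\delta<1$, and put
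\[ \gamma:=\eps/(4r),\qquad c_1:=\tfrac12(\gamma^2\delta)^r. \]
For $q\in\NN$ let $p:=\lceil\delta q\rceil$, and let $I$ be an index set with $|I|\leq q^6$. We regard the words of length at most $r$ over the alphabets $[q]$ and $[q+p]$ as the vertices of two rooted trees. The words of length $i$ form level $i$.

Suppose that a shift $\xi(b,j,u)\in[p]$ is given for each $b\in I$, $j\in[q^2]$ and each word $u$ of length less than $r$ over $[q]$. We define maps $g_{b,j}$ from the first tree to the second by
\[ g_{b,j}(t_1,\ldots,t_i):=(t'_1,\ldots,t'_i),\qquad t'_l:=t_l+\xi\bigl(b,j,(t_1,\ldots,t_{l-1})\bigr). \]
They respect prefixes and are increasing on each level. For $S\subseteq I\times[q]^i$, we call a triple $(b,t,j)$ with $(b,t)\in S$ and $j\in[q^2]$ an \emph{edge} of $S$. It \emph{ends} in $g_{b,j}(t)$. Let $\cN(S)$ be the set of endpoints, and let $e(S,Y)$ be the number of edges of $S$ which end in $Y$.

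\begin{Definition}
A subset $Y$ of level $i\geq1$ of the second tree is \emph{sparse} if every vertex of level $i-1$ has at most $\gamma^2p$ children in $Y$.
\end{Definition}

\begin{LemmaS}\label{L:level}
If $q$ is sufficiently large in terms of $r$ and $\eps$, then the shifts can be chosen such that for all $1\leq i\leq r$, all $S\subseteq I\times[q]^i$ and all sparse $Y\subseteq[q+p]^i$ we have
\[ e(S,Y)\leq|Y\cap\cN(S)|+4\gamma q^2|S|. \]
\end{LemmaS}

\begin{proof}
Choose the shifts independently and uniformly. Fix $i$ and $S\neq\varnothing$, and condition on all shifts $\xi(b,j,u)$ with $u$ of length less than $i-1$. For each vertex $w$ of level $i-1$, this determines the number $L(w)$ of edges of $S$ which end in a child of $w$. We have $\sum_wL(w)=q^2|S|$.

We group the edges $(b,t,j)$ into packets according to $(b,j,u)$, where $u$ is the parent of $t$. A packet has at most $q$ edges. They end in distinct children of $g_{b,j}(u)$, which are determined by the one shift $\xi(b,j,u)$. We reveal these shifts one after another in a fixed order. An edge is called \emph{late} if it ends in a child of $w$ in which more than $L(w)/(\gamma p)$ edges of earlier packets end. At any moment $w$ has at most $\gamma p$ such children. So, given the earlier packets, each edge of the next packet is late with probability at most $\gamma$.

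Let $n_l$ be the size of the $l$-th packet, let $Z_l$ be the number of its late edges, and let $Z:=\sum_lZ_l$. Since $2^x\leq1+x$ on $[0,1]$, the conditional expectation of $2^{Z_l/q}$ is at most $e^{\gamma n_l/q}$. Hence $\EE\,2^{Z/q}\leq e^{\gamma q|S|}$. As $3\log2>2$, Markov's inequality gives
\[ \Pr\bigl(Z>3\gamma q^2|S|\bigr)\leq e^{-\gamma q|S|}. \]
For each $i$ there are at most $q^{(6+r)m}$ sets $S$ of size $m$, and $r\sum_{m\geq1}(q^{6+r}e^{-\gamma q})^m<1$ for large $q$. So there is a choice of shifts for which $Z\leq3\gamma q^2|S|$ holds for all $i$ and $S$.

Fix such a choice and let $Y$ be sparse. In a child of $w$ there end at most $1+L(w)/(\gamma p)$ edges which are not late. Therefore
\[ e(S,Y)\leq|Y\cap\cN(S)|+\sum_w\gamma^2p\,\frac{L(w)}{\gamma p}+Z\leq|Y\cap\cN(S)|+4\gamma q^2|S|.\qedhere \]
\end{proof}

\begin{propositionS}\label{P:inner}
Let the shifts be as in Lemma \ref{L:level}. If $S\subseteq I\times[q]^r$ satisfies $q^2|S|\leq c_1q^r$, then
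\[ |\cN(S)|\geq(1-\eps)q^2|S|. \]
\end{propositionS}

\begin{proof}
For a vertex $y$ of the second tree let $\wt(y)$ be the number of elements of $\cN(S)$ with prefix $y$. We call a vertex $y$ of level $i$ \emph{heavy} if $\wt(y)\geq(\gamma^2p)^{r-i}$. Every element of $\cN(S)$ is heavy. The root is not heavy, since $|\cN(S)|\leq c_1q^r<(\gamma^2p)^r$.

Let $Y_i$ be the set of heavy vertices of level $i$ which have no heavy proper prefix. A vertex which is not heavy has fewer than $\gamma^2p$ heavy children, so $Y_i$ is sparse. Each element of $\cN(S)$ has exactly one prefix in $Y_1\cup\cdots\cup Y_r$. In particular,
\begin{equation}\label{E:partition}
\sum_{i=1}^r\sum_{y\in Y_i}\wt(y)=|\cN(S)|.
\end{equation}

Fix $i$. For $m\geq1$ let $S_m$ be the set of $(b,u)\in I\times[q]^i$ for which there are at least $m$ words $t$ with prefix $u$ and $(b,t)\in S$. Then $\sum_m|S_m|=|S|$. The number of edges of $S$ whose endpoint has a prefix in $Y_i$ equals $\sum_me(S_m,Y_i)$. Since the maps $g_{b,j}$ are injective, $y\in\cN(S_m)$ implies $\wt(y)\geq m$. By Lemma \ref{L:level} we get
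\[ \sum_{m\geq1}e(S_m,Y_i)\leq\sum_{m\geq1}|Y_i\cap\cN(S_m)|+4\gamma q^2|S|\leq\sum_{y\in Y_i}\wt(y)+4\gamma q^2|S|. \]
Summing over $i$ counts each of the $q^2|S|$ edges of $S$ once. With \eqref{E:partition} we conclude $q^2|S|\leq|\cN(S)|+4r\gamma q^2|S|$.
\end{proof}

\section{The main theorems}

\subsection{Almost Ramanujan coverings}

The following product and its analysis are adapted from \cite{BT}. What matters for us is that each of its steps multiplies the number of pieces by an absolute constant.

\begin{Lemma}\label{L:wide}
Let $(\psi_a)_{a\in[\Delta]}$ be permutations of $[N]$ with $8$ pieces whose averaging operator $B$ has norm at most $\nu\leq1$ on $\mathbf 1^\perp$. Let $s\in\NN$ and $T:=\Delta^s$, and let $c_1,\ldots,c_D$ be a $\nu$-sample of $[T]$. Then these data define $D^{s+1}$ permutations of $[T]\times[N]$, each with $2\cdot16^s$ pieces, whose averaging operator has norm at most $(s+2)^2\nu^s$ on $\mathbf 1^\perp$.
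\end{Lemma}

\begin{proof}
Write $t\in[T]=\ZZ/T\ZZ$ as $t=\sum_{i=1}^sa_i(t)\Delta^{i-1}$ with digits $a_i(t)\in[\Delta]$, and put
\[ \rho_j(t,x):=(t+c_j,x),\qquad G_i(t,x):=(t,\psi_{a_i(t)}(x)). \]
Each $\rho_j$ has two pieces. Each $G_i$ has eight pieces: its $l$-th piece is the union, over all $t$, of the $l$-th pieces of the maps $\psi_{a_i(t)}$. We take all the permutations
\[ \rho_{j_s}\circ G_s\circ\rho_{j_{s-1}}\circ\cdots\circ\rho_{j_1}\circ G_1\circ\rho_{j_0}. \]
They have $2\cdot16^s$ pieces, and their averaging operator is $X=HG_1^*HG_2^*\cdots G_s^*H$, where $H$ is the mean of the $\rho_j^*$. Let $J$ be the operator which averages over $t$, and let $H^\perp:=H-J$. By the definition of a sample, $\|H^\perp\|\leq\nu$.

We claim that for $1\leq i\leq l\leq s$ and all $K_i,\ldots,K_{l-1}\in\{H,J\}$ we have
\begin{equation}\label{E:indep}
JG_i^*K_iG_{i+1}^*\cdots K_{l-1}G_l^*J=B^{l-i+1}J,
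\end{equation}
where $B$ acts on the variable $x$. Both $H$ and $J$ are means of rotations in $t$. So it suffices to prove \eqref{E:indep} when each $K_m$ is a single rotation. In this case the left hand side sends $g$ to the function
\[ x\mapsto\frac1T\sum_{t}(Jg)\bigl(\psi_{a_l(t+b_l)}\circ\cdots\circ\psi_{a_i(t+b_i)}(x)\bigr) \]
for certain constants $b_i,\ldots,b_l$. Modulo $\Delta$, the digit $a_m(t+b_m)$ is the sum of $a_m(t)$ and a function of $a_1(t),\ldots,a_{m-1}(t)$. For uniformly distributed $t$, the digits $a_i(t+b_i),\ldots,a_l(t+b_l)$ are therefore independent and uniformly distributed. This proves \eqref{E:indep}.

Now substitute $H=J+H^\perp$ in each of the $s+1$ places in $X$, and expand. By \eqref{E:indep}, a product $JG_i^*H^\perp\cdots H^\perp G_l^*J$ with at least one factor $H^\perp$ is an alternating sum of equal terms, and so it vanishes. Hence only those terms survive in which the factors $J$, if there are any, occupy consecutive places. There are at most $(s+2)^2$ of them.

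All operators in question preserve $\mathbf 1^\perp$. The term without $J$ has norm at most $\nu^{s+1}$. In a term with $m+1$ factors $J$, these combine with the operators between them to $B^mJ$, which has norm at most $\nu^m$ on $\mathbf 1^\perp$. There remain $s-m$ factors $H^\perp$. So each surviving term has norm at most $\nu^s$ on $\mathbf 1^\perp$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $s$ be the least positive integer such that $\lambda:=2^{-2s-2}\leq\lambda_0$ and $(s+2)^22^{-s^2}\leq\beta$. Then
\[ s=O\bigl(\sqrt{\log(1/\beta)}\bigr)\qquad\text{and}\qquad4^{s^2}\leq\beta^{-2}\,2^{O(s)}. \]
Put $\nu:=2\sqrt\lambda=2^{-s}$. Proposition \ref{P:perm} with $h=2^v$ provides $\Delta=2^{20s+28}$ permutations of $[N]$ as required in Lemma \ref{L:wide}, where $N=2^v\cdot16\lambda^{-2}$. For $T=\Delta^s$, Lemma \ref{L:sample} gives a $\nu$-sample of $[T]$ of length $D=O(s^24^s)$.

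Lemma \ref{L:wide} now yields a regular graph $F$ on $[n]\sqcup[n]$, where $n=TN=2^vn_0$ and $n_0:=16\lambda^{-2}T$. It satisfies $\sigma(F)\leq(s+2)^22^{-s^2}\leq\beta$, and it is $d$-monotone for
\[ d=2\cdot16^sD^{s+1}\leq4^{s^2}\,2^{O(s\log s)}\leq\beta^{-2}\,2^{O(s\log s)}. \]
The permutations and their pieces are computable in time polynomial in $n$.
\end{proof}

\subsection{Lossless coverings}

\begin{proof}[Proof of Theorem B]
We may assume $\eps<1/5$, and it suffices to prove the assertion with $5\eps$ in place of $\eps$.

\emph{The parameters.} Put $r:=144$ and $\Lambda:=\lceil1/\eps\rceil$. Choose $\delta>0$ with $(1+2\delta)^r(1+5\delta)\leq1+1/\Lambda$. Let $c_1$ be as in Section \ref{S:tree}, and put $c:=\eps\delta c_1/8$. These numbers depend only on $\eps$.

Given $d$, let $q$ be the power of $2$ with $q^6\leq d/\Lambda<64q^6$, and put $K:=\lfloor d/(\Lambda q^2)\rfloor$. Then $q^4\leq K\leq64q^4$. By choosing $d_0$ large we may assume that $q$ is as large as we please in terms of $\eps$. In particular,
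\[ (1-\eps)d\leq\Lambda Kq^2\leq d,\qquad\Lambda K\leq q^6,\qquad p=\lceil\delta q\rceil\leq2\delta q. \]
Let $T:=[q]^r$ and $T':=[q+p]^r$. Proposition \ref{P:inner} with $I:=[\Lambda]\times[K]$ gives increasing maps $g_{(b,s),j}\colon T\to T'$. They do not depend on $n$ and can be found by exhaustive search.

Let $n_1:=n-\lfloor n/\Lambda\rfloor$ and $N:=\lceil n_1/q^r\rceil$, so that $n\leq2q^rN$. For large $n$, Lemma \ref{L:outer} with $\lambda:=q^{-4}$ gives $\Delta$ increasing maps $\varphi_a\colon[N]\to[N']$, where $K\leq q^{24}\leq\Delta\leq q^{36}$. We index them by the field $\FF_\Delta$ and identify $[K]$ with a subset of $\FF_\Delta$. Since $\Delta^4$ divides $q^r$, there is a map from $T$ onto the set of polynomials of degree at most $3$ over $\FF_\Delta$ whose fibres all have the same size. Let $a(t,s)$ be the value at $s\in[K]$ of the polynomial assigned to $t$. For uniformly distributed $t$, the elements $a(t,s)$ with $s\in[K]$ are uniformly distributed and $4$-wise independent.

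\emph{The maps.} For $b\in[\Lambda]$ let $\iota_b$ be the increasing map from $\{z\in[n]\mid z\not\equiv b \bmod\Lambda\}$ onto an initial segment of $T\times[N]$. For $s\in[K]$ and $j\in[q^2]$ we compose $\iota_b$ with the increasing map
\[ T\times[N]\to T'\times[N'],\qquad(t,x)\mapsto\bigl(g_{(b,s),j}(t),\ \varphi_{a(t,s)}(x)\bigr). \]
For large $n$ we have
\[ |T'|\,N'\leq(1+2\delta)^r(1+5\delta)\,q^rN\leq(1+1/\Lambda)(n_1+q^r)\leq n. \]
So we may identify $T'\times[N']$ with an initial segment of $[n]$. We obtain $\Lambda Kq^2$ explicit increasing partial maps $[n]\to[n]$, and we add empty maps to get a family $F$ of $d$ maps.

\emph{The expansion.} Let $S\subseteq[n]$ with $|S|\leq cn/d$. Put
\[ \hat S:=\{(b,\iota_b(z))\mid z\in S,\ z\not\equiv b \bmod\Lambda\}\subseteq[\Lambda]\times T\times[N], \]
so that $|\hat S|=(\Lambda-1)|S|$. For $y\in[N']$ let
\[ S_y:=\{((b,s),t)\in I\times T\mid\varphi_{a(t,s)}(x)=y\ \text{for some } x \text{ with } (b,t,x)\in\hat S\}. \]
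The maps $\varphi_a$ are injective, so $\sum_y|S_y|=K|\hat S|$. Moreover $F(S)$ is the disjoint union of the sets $\cN(S_y)\times\{y\}$. Proposition \ref{P:inner} applies to $S_y$ unless $y$ belongs to
\[ Y:=\{y\in[N']\mid q^2|S_y|>c_1q^r\}. \]
We have
\begin{equation}\label{E:Y}
|Y|\leq\frac{Kq^2|\hat S|}{c_1q^r}\leq\frac{d|S|}{c_1q^r}\leq\frac{2cN}{c_1}=\frac{\eps\delta N}{4}.
\end{equation}
So Lemma \ref{L:outer} applies to $Y$. Let $\omega$ be the function defined there.

For $(t,x)\in T\times[N]$ let $Z(t,x)$ be the number of $s\in[K]$ with $\varphi_{a(t,s)}(x)\in Y$. We call $(t,x)$ \emph{bad} if $Z(t,x)>\eps K$. For fixed $x$ and uniformly distributed $t$, the number $Z(t,x)$ is a sum of $K$ indicator variables with mean $\omega(x)$ which are $4$-wise independent. Hence
\[ \EE\bigl(Z(t,x)-K\omega(x)\bigr)^4\leq K\omega(x)+3K^2\omega(x)^2\leq4K^2\omega(x). \]
If $\omega(x)\leq\eps/2$, it follows that $(t,x)$ is bad for a proportion of at most $64\omega(x)/(\eps^4K^2)$ of all $t$. By Lemma \ref{L:outer} and the first inequality of \eqref{E:Y}, the number of bad pairs is at most
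\[ q^r|Y|\Bigl(\frac{16\lambda^2}{\eps^2}+\frac{64}{\eps^4K^2}\Bigr)\leq\frac{80\,q^{r-8}|Y|}{\eps^4}\leq\frac{5120\,|\hat S|}{c_1\eps^4q^2}. \]
For large $q$ this is at most $\eps|\hat S|/\Lambda$. So at most $\eps|\hat S|$ elements $(b,t,x)\in\hat S$ have a bad pair $(t,x)$. Each of them contributes at most $K$ to $\sum_{y\in Y}|S_y|$, and every other element of $\hat S$ contributes at most $\eps K$. Thus $\sum_{y\in Y}|S_y|\leq2\eps K|\hat S|$. We conclude with Proposition \ref{P:inner} that
\[ |F(S)|\geq(1-\eps)q^2\sum_{y\notin Y}|S_y|\geq(1-\eps)(1-2\eps)\,Kq^2(\Lambda-1)|S|\geq(1-5\eps)\,d\,|S|.\qedhere \]
\end{proof}

\section{Applications}

A graph has \emph{page number} (respectively \emph{queue number}) at most $d$ if its vertices can be ordered on a line and its edges coloured with $d$ colours such that no two edges of the same colour cross (respectively are nested). Expanders for which these numbers are bounded were derived from \cite{BY}; see \cite{DW,DSW}. Our theorems relate these numbers to the quality of the expansion.

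\begin{corollaryS}
The graphs of Theorems A and B have page number and queue number at most $d$. In particular, there are arbitrarily large regular bipartite graphs with normalized second singular value at most $\beta$ whose page number and queue number are at most $\beta^{-2-o(1)}$ as $\beta\to0$.
\end{corollaryS}

\begin{proof}
Give the edges of $f_j$ the colour $j$, and list the sources in increasing order. If the sinks follow in decreasing order, then no two edges of the same colour cross. If they follow in increasing order, then no two such edges are nested.
\end{proof}

Finally we return to the Kronecker quiver. Equation \eqref{E:equal} translates Theorem B into a statement on push-downs.

\begin{corollaryS}
Let $F$ be as in Theorem B, and let $k$ be any field. Then every subrepresentation of $K_F$ with dimension vector $(a,b)$ and $a\leq cn/d$ satisfies $b\geq(1-\eps)da$.
\end{corollaryS}

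\begin{Remark}
We do not know whether the term $o(1)$ in Theorem A can be removed, or whether a monotone graph of constant degree can be lossless from both sides.
\end{Remark}

\end{document}
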